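\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle\lambda\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\comp}{\mathrm{comp}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\title{Complete resonance expansions of waves on hyperbolic surfaces of infinite area}
\author{Claude}
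\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the resonant states of every non-elementary convex co-compact hyperbolic surface are complete. The cosine and sine operator families on such a surface are the Abel--Lidskii sums of their resonance terms, with no remainder. In the convex core the expansions hold at all positive times and for all square integrable data. On a compact subset of the interior of the core one may change the metric at will and add any bounded complex matrix potential. Thus neither self-adjointness, nor a spectral gap, nor a condition on the trapped set is needed. In particular, no nonzero wave with compactly supported data decays faster than every exponential. The proofs rest on a sector about the negative real axis that contains only finitely many resonances. For hyperbolic metrics we find the exact opening of this sector in terms of the shortest orthogeodesic of the core.
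\end{abstract}

\maketitle

\section{Introduction}\label{s1}

In this paper we recover the solutions of the wave equation
\begin{equation}\label{cauchy}
u''(t)=Au(t),\qquad u(0)=u_0,\quad u'(0)=u_1,
\end{equation}
on a surface with hyperbolic funnels from the eigenvalues and scattering resonances of $A$, exactly and with no remainder. Here $A=\Delta+\frac14+V$, and $V$ is a bounded complex matrix potential. The operator $A$ generates a cosine family $C(\cdot)$ with sine family $S(\cdot)$, and $u(t)=C(t)u_0+S(t)u_1$. The resolvent $R_A(\lambda)=(\lambda^2-A)^{-1}$ extends from a right half-plane to a meromorphic function on $\CC$ whose values map $L^2_\comp$ to $L^2_\loc$. We call all of its poles \textit{resonances}, including those that come from eigenvalues, and denote their set by $\cN$.

To explain the problem, we recall that a resonance expansion is usually a formula of the type
\begin{equation}\label{finite}
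u(t)=\sum_{\re\mu>-\gamma}\ \Res_{\lambda=\mu}\,e^{\lambda t}R_A(\lambda)(\lambda u_0+u_1)+O(e^{-\gamma t}),
\end{equation}
with a finite sum and a local estimate of the remainder. Such formulas go back to Lax and Phillips \cite{LaxP} and Vainberg \cite{V}; see \cite{DZ}. Latushkin and Pogan \cite{LP} recently proved them for non-self-adjoint generators of cosine families. They assume that to the right of some curve there are finitely many resonances and the resolvent obeys suitable bounds. In the presence of trapping this assumption holds at best in a narrow strip. On a convex co-compact hyperbolic surface the leading term of the wave was found by Guillarmou and Naud \cite{GN}, and a strip with finitely many resonances and polynomial bounds by Bourgain and Dyatlov \cite{BD}. Wide strips, however, contain infinitely many resonances \cite{GZ3}. The expansions for trapping systems in \cite{BZ,TZ} use only resonances very close to the imaginary axis, and those in \cite{CZ} treat the modular surface and the hyperbolic cylinder. All of them have a remainder.

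This leaves open the basic question of whether the resonances account for the whole wave. In general they do not. Christiansen \cite{C} constructed nonzero complex potentials in odd dimensional Euclidean space with no resonances at all, and Warnick \cite{W} discusses the incompleteness of quasinormal modes. The positive results we know of concern one dimensional problems, separated equations, or finitely many scattering channels. An example is Beyer's theorem \cite{Be} on the P\"oschl--Teller potential; see \cite{AW,CKB} for recent work on black holes in the physics literature. We know of no earlier completeness theorem for a scatterer with chaotic trapping and infinitely many channels.

Our surfaces consist of a compact part, which is arbitrary, and finitely many ends with the metric $dr^2+\cosh^2r\,dy^2$ for $r>-d$, where $d>0$. The potential vanishes on the ends. Thus each end is a funnel $r\ge0$ together with a collar of width $d$ on the inner side of its closed geodesic. Every non-elementary convex co-compact hyperbolic surface has this form. We write $X_a$ for the compact set obtained by removing $\{r>a\}$, so that in the hyperbolic case $X_0$ is the convex core.

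Our first aim is to prove that for $f\in L^2(X_a)$ and $t>\max\{0,a+b\}$,
\begin{align}
C(t)f&=\lim_{\eps\downarrow0}\ \lim_{j\to\infty}\sum_{\mu\in\cN,\ |\mu-\omega|<\rho_j}\ \Res_{\lambda=\mu}\,w_\eps(\lambda)\lambda e^{\lambda t}R_A(\lambda)f,\label{aim1}\\
S(t)f&=\lim_{\eps\downarrow0}\ \lim_{j\to\infty}\sum_{\mu\in\cN,\ |\mu-\omega|<\rho_j}\ \Res_{\lambda=\mu}\,w_\eps(\lambda)e^{\lambda t}R_A(\lambda)f\label{aim2}
\end{align}
in $L^2(X_b)$. Here $\omega$ is a fixed number, $\rho_j\to\infty$, and the $w_\eps$ are explicit scalar weights that tend to $1$ and do not depend on $f$. No regularity of $f$ is required. For $a=b=0$ the formulas hold at every positive time.

Our second aim is \textit{completeness}. Each resonance $\mu$ carries a finite dimensional space of solutions of the form $e^{\mu t}\sum_jt^jv_j$, the resonant waves. We show that their Cauchy data span a dense subspace of $H^1_\loc\times L^2_\loc$. Dually, compactly supported data that excite no resonance must vanish. In particular, a nonzero wave with such data cannot decay faster than every exponential on any open set.

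To reach these goals we follow the scheme of Keldysh \cite{K} and Lidskii \cite{Li}. It needs an upper bound for the order of the resolvent, and good estimates on rays that cut the plane into sufficiently narrow sectors. The order is two, as Guillop\'e and Zworski \cite{GZ1,GZ2} showed for $V=0$. The difficulty is to find rays in the left half-plane, which contains about $\rho^2$ resonances of modulus at most $\rho$. Our main observation is that the sector
\begin{equation}\label{aim3}
|\arg(-\lambda)|\le\vartheta,\qquad \vartheta<\vartheta_d:=\arctan(2d/\pi),
\end{equation}
contains only finitely many of them. Indeed, we express $R_A(-\lambda)$ through $R_A(\lambda)$ and the inverse of $I-\sin(\pi\lambda)T(\lambda)$, where $T(\lambda)$ describes reflection by the compact part. A reflected wave crosses the collar twice, so $T(\lambda)$ is roughly of size $e^{-2d\re\lambda}$. In the sector this beats the growth of $\sin\pi\lambda$. The two remaining sectors of the left half-plane have opening less than $\pi/2$, which is what order two requires.

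Finally, we show that \eqref{aim3} is sharp for hyperbolic surfaces. If $\ell_\perp$ is the length of the shortest orthogeodesic of the convex core, then the critical half-angle is exactly $\arctan(\ell_\perp/\pi)$.

Our formula for $R_A(-\lambda)$ is a variant of the functional equation for the resolvent and the relative scattering matrix, see \cite{GZ2,B2}. The closest precedent we know for the sector is Borthwick's analysis \cite{B1} of a separable model, a funnel continued past its closed geodesic. We point out the limits of our results. Cusps are not allowed, the perturbation may not enter the funnels, and we do not prove that the weights $w_\eps$ can be dropped.

\noindent\textbf{Plan of the paper.} In Section~\ref{s2} we state the hypothesis and study the separated equation in the funnels. In Section~\ref{s3} we extend the resolvent and bound its order. In Section~\ref{s4} we establish the sector \eqref{aim3}. In Section~\ref{s5} we prove \eqref{aim1}, \eqref{aim2} and completeness. Section~\ref{s6} contains examples and the proof of sharpness. The main results are Theorems~\ref{t:sector}, \ref{t:expansion}, \ref{t:unique}, \ref{t:dense} and \ref{t:sharp}. Appendix~\ref{sA} lists the facts from function theory that we use.

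\noindent\textbf{A glossary of notation.} We write $\lambda=\sigma+i\tau$ and $\la=1+|\lambda|$. The Laplacian $\Delta$ is nonpositive. The norm of an operator from $L^2(X_a)$ to $L^2(X_b)$ is $\|\cdot\|_{a,b}$, the trace norm is $\|\cdot\|_1$, and $s_j(\cdot)$ are the singular values. The symbols $\lesssim$, $\asymp$ and the positive constants $c$, $M$ never depend on $\lambda$, on the Fourier mode, or on the data. We put $\mathrm{gd}\,r=\int_0^r\sech x\,dx$, so that $\mathrm{gd}\,r<\pi/2$. A meromorphic operator function is \textit{finitely meromorphic} if its singular Laurent coefficients have finite rank.

\section{Preliminaries}\label{s2}

\subsection{The generator}
Throughout the paper we assume the following.

\noindent\textbf{Hypothesis (F).} $X$ is a smooth, connected, complete Riemannian surface without boundary, and
\begin{enumerate}
\item[(i)] there is an open set $Y\subset X$ with compact complement that is isometric to $(-d,\infty)_r\times L_y$ with the metric $dr^2+\cosh^2r\,dy^2$, where $d>0$ and $L$ is a nonempty finite union of disjoint circles;
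\item[(ii)] $V\in L^\infty(X,\CC^{m\times m})$ vanishes on $Y$.
\end{enumerate}

For $a>-d$ we put $X_a=X\setminus\{r>a\}$, and we identify $L$ with $\partial X_0$. All functions take values in $\CC^m$. The operator $A=\Delta+\frac14+V$ in $L^2(X)$ is a bounded perturbation of a self-adjoint operator bounded from above. Hence it generates a cosine family \cite[Section 3.14]{ABHN}. We fix $\omega$ larger than the exponential growth bounds of $C(\cdot)$ and $S(\cdot)$, with $\omega^2>\frac54+\|V\|_\infty$. Then $\|R_A(\lambda)\|\lesssim1$ for $\sigma\ge\omega$. For $u_0,u_1\in L^2(X)$ the solution of \eqref{cauchy} satisfies
\begin{equation}\label{laplace}
F(\lambda):=R_A(\lambda)(\lambda u_0+u_1)=\int_0^\infty e^{-\lambda t}u(t)\,dt,\qquad\sigma\ge\omega.
\end{equation}

\subsection{Separation of variables in the funnels}
Let $\{e_k\}_{k\ge1}$ be an orthonormal basis of $L^2(L)$ with $-e_k''=\nu_k^2e_k$ and $0\le\nu_1\le\nu_2\le\dots$. The multiplicities are bounded, and $1+\nu_k\asymp k$. We identify $\phi\in L^2(L)$ with its sequence of coefficients $\phi_k$. The \textit{modes} of a function $u$ on $Y$ are $u_{[k]}(r)=\sqrt{\cosh r}\,\langle u(r,\cdot),e_k\rangle$. The equation $(\lambda^2-A)u=0$ on $Y$ says that each mode solves
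\begin{equation}\label{ode}
v''=Qv,\qquad Q=\lambda^2+(\nu^2+\tfrac14)\sech^2r,
\end{equation}
with $\nu=\nu_k$. The Jost solution of \eqref{ode} is the Ferrers function
\begin{equation}\label{jost}
\psi_\nu(r,\lambda)=\mathsf P^{-\lambda}_{-\frac12+i\nu}(\tanh r)=\frac{e^{-\lambda r}}{\Gamma(1+\lambda)}\,{}_2F_1\Big(\tfrac12+i\nu,\tfrac12-i\nu;1+\lambda;\frac1{1+e^{2r}}\Big).
\end{equation}
It is entire in $\lambda$. With $z_\pm=(\lambda\pm i\nu)/2$, formulas 14.5.1 and 14.5.2 of \cite{DLMF} give
\begin{equation}\label{values}
\psi_\nu(0,\lambda)=\frac{2^{-\lambda}\sqrt\pi}{\Gamma(\frac34+z_+)\Gamma(\frac34+z_-)},\qquad
\psi_\nu'(0,\lambda)=-\frac{2^{1-\lambda}\sqrt\pi}{\Gamma(\frac14+z_+)\Gamma(\frac14+z_-)}.
\end{equation}
These two numbers never vanish together, so $\psi_\nu(\cdot,\lambda)\not\equiv0$ for every $\lambda$. The first one vanishes exactly on $\cZ_\nu=\{-\frac32-2j\pm i\nu:j=0,1,\dots\}$. We put
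\[
\cZ=\bigcup_k\cZ_{\nu_k},\qquad\delta_\nu(\lambda)=\min\{1,\mathrm{dist}(\lambda,\cZ_\nu)\},\qquad\delta(\lambda)=\inf_k\delta_{\nu_k}(\lambda).
\]
Let $c_\nu$ and $s_\nu$ be the solutions of \eqref{ode} with Cauchy data $(1,0)$ and $(0,1)$ at $r=0$. They are entire and even in $\lambda$. We define
\begin{equation}\label{np}
n_\nu(\lambda)=-\frac{\psi_\nu'(0,\lambda)}{\psi_\nu(0,\lambda)},\qquad p_\nu(r,\lambda)=\frac{\psi_\nu(r,\lambda)}{\psi_\nu(0,\lambda)}=c_\nu(r,\lambda)-n_\nu(\lambda)s_\nu(r,\lambda).
\end{equation}

\begin{lemma}\label{l:n}
The following assertions hold for all $\nu\ge0$.
\begin{enumerate}
\item[(i)] As meromorphic functions of $\lambda$,
\begin{gather}
n_\nu(-\lambda)=n_\nu(\lambda)\,\frac{\cosh\pi\nu-\sin\pi\lambda}{\cosh\pi\nu+\sin\pi\lambda},\label{reflect}\\
(\cosh\pi\nu+\sin\pi\lambda)\,p_\nu(r,-\lambda)=\cosh(\pi\nu)\,p_\nu(r,\lambda)+\sin(\pi\lambda)\,p_\nu(-r,\lambda).\label{connect}
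\end{gather}
\item[(ii)] If $\sigma\ge0$, then $|\cosh\pi\nu+\sin\pi\lambda|\gtrsim\delta_\nu(-\lambda)^2e^{\pi\max\{\nu,|\tau|\}}$.
\item[(iii)] $|n_\nu(\lambda)|\lesssim(\la+\nu)\delta_\nu(\lambda)^{-2}$ on $\CC$. If $\nu\ge2\la$, then $|n_\nu(\lambda)-\nu|\lesssim\la$.
\end{enumerate}
\end{lemma}
\begin{proof}
Euler's reflection formula gives
\[
\frac{\Gamma(\frac34-z)}{\Gamma(\frac14-z)}=\frac{\Gamma(\frac34+z)}{\Gamma(\frac14+z)}\cdot\frac{\sin\pi(\frac14-z)}{\sin\pi(\frac14+z)},
\]
and $2\sin\pi(\frac14\pm z_+)\sin\pi(\frac14\pm z_-)=\cosh\pi\nu\pm\sin\pi\lambda$. This proves \eqref{reflect}. Since $c_\nu$ is even and $s_\nu$ is odd in $r$, \eqref{connect} follows from \eqref{np} and \eqref{reflect}. Assertion (ii) follows from the same factorization and the inequality $|\sin\pi z|\gtrsim\min\{1,\mathrm{dist}(z,\mathbb Z)\}e^{\pi|\im z|}$.

By Stirling's formula, $\Gamma(\frac34+z)/\Gamma(\frac14+z)=z^{1/2}(1+O(1/|z|))$ for $|z|\ge\frac12$, $|\arg z|\le\frac{2\pi}3$. This gives the first bound in (iii) for $\sigma\ge0$, and \eqref{reflect} with (ii) gives it for $\sigma\le0$. If $\nu\ge2\la$, then both $z_\pm$ lie in the range of Stirling's formula, so $n_\nu(\lambda)=\nu(1+\lambda^2/\nu^2)^{1/2}(1+O(1/\nu))$.
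\end{proof}

In sectors of the right half-plane we need two-sided estimates that are uniform in $\nu$. We put $\Phi_\nu(r)=\int_0^r\re\sqrt Q\,dx$. This is an odd function of $r$.

\begin{lemma}\label{l:wkb}
Let $\vartheta<\pi/2$. If $|\arg\lambda|\le\vartheta$ and $|\lambda|$ exceeds a constant depending only on $\vartheta$, then $p_\nu$ has no real zeros, and on each compact interval of $r$
\begin{gather}
|p_\nu(r,\lambda)|\asymp e^{-\Phi_\nu(r)},\qquad|p_\nu'(r,\lambda)|\lesssim(|\lambda|+\nu)e^{-\Phi_\nu(r)},\label{wkb}\\
\max\{\sigma,\,c(|\lambda|+\nu)\}\le\Phi_\nu'(r)\le\sigma+(\nu+\tfrac12)\sech r.\label{phase}
\end{gather}
In particular, $e^{\Phi_\nu(r)}\le e^{\sigma r}$ for $r\le0$, and $e^{\Phi_\nu(r)}\lesssim e^{\sigma r}\sqrt{\cosh\pi\nu}$ for all $r$.
\end{lemma}
\begin{proof}
Write $Q=\lambda^2+q$ with $q\ge0$. In the sector, $|Q|\asymp|\lambda|^2+q$ and $\re\sqrt Q\ge c|Q|^{1/2}$ on all of $\RR$. Since $|q'|\le2q$, we also have $|(\sqrt Q)'|\le M|Q|^{1/2}$. The function $\zeta=-\psi_\nu'/\psi_\nu-\sqrt Q$ tends to $0$ as $r\to+\infty$ and satisfies $\zeta'=\zeta(2\sqrt Q+\zeta)-(\sqrt Q)'$. At a point where $|\zeta|=M/c$ we get
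\[
|\zeta|'\ge\frac Mc\Big(2c|Q|^{1/2}-\frac Mc\Big)-M|Q|^{1/2}>0,
\]
provided $|\lambda|$ is large. Integrating backward from $+\infty$, we conclude that $|\zeta|<M/c$ on $\RR$. This proves \eqref{wkb} and the absence of zeros. The identity $2(\re\sqrt Q)^2=|Q|+\re Q$ gives $\sigma^2\le(\re\sqrt Q)^2\le\sigma^2+q$, and \eqref{phase} follows. The last assertion holds because $\mathrm{gd}\,r<\pi/2$.
\end{proof}

\section{The meromorphic extension and its order of growth}\label{s3}

For $V=0$ the results of this section are essentially contained in \cite{MM,GZ1,GZ2}. We give a proof that covers complex potentials.

\begin{definition}
Let $f\in L^2(X_a)$. A solution $u\in H^2_\loc(X)$ of $(\lambda^2-A)u=f$ is \textit{$\lambda$-outgoing} if each mode $u_{[k]}$ is a multiple of $\psi_{\nu_k}(\cdot,\lambda)$ for $r>a$.
\end{definition}

If $\sigma\ge\omega$, then $\psi_\nu$ spans the solutions of \eqref{ode} that are square integrable at $+\infty$. So $R_A(\lambda)f$ is $\lambda$-outgoing. Let $R_D(\lambda)$ be the outgoing resolvent of the funnels $\{r>0\}$ with the Dirichlet condition on $L$. It acts on the $k$th mode through the kernel
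\[
D_\nu(\lambda)(r,r')=s_\nu(\min\{r,r'\},\lambda)\,p_\nu(\max\{r,r'\},\lambda),\qquad\nu=\nu_k.
\]

\begin{lemma}\label{l:dirichlet}
For each $a>0$, the norm of $D_\nu(\lambda)$ in $L^2(0,a)$ is $\lesssim\delta_\nu(\lambda)^{-2}e^{M|\lambda|}$, uniformly in $\nu$ and $\lambda\in\CC$. Hence $R_D(\cdot)$ is finitely meromorphic with poles in $\cZ$.
\end{lemma}
\begin{proof}
For $\sigma\ge1$, $D_\nu(\lambda)$ is the resolvent of a nonnegative operator at $-\lambda^2$, so its norm is at most $1$. Put $\kappa(r)=\la+(\nu+\frac12)\sech r$. Then $|Q|\le\kappa^2$ and $|\kappa'|\le\kappa$. Gronwall's inequality for $\kappa^2|s_\nu|^2+|s_\nu'|^2$ gives $|s_\nu(r,\lambda)|\lesssim e^{a|\lambda|+\nu\,\mathrm{gd}\,a}$ on $[0,a]$. By \eqref{np} and \eqref{reflect},
\[
D_\nu(-\lambda)(r,r')-D_\nu(\lambda)(r,r')=\frac{2n_\nu(\lambda)\sin\pi\lambda}{\cosh\pi\nu+\sin\pi\lambda}\,s_\nu(r,\lambda)s_\nu(r',\lambda).
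\]
Since $2\,\mathrm{gd}\,a<\pi$, Lemma~\ref{l:n} yields the required bound in the half-plane $\sigma\le-1$. In the strip $|\sigma|\le1$ each $D_\nu$ is holomorphic and of exponential type. On the boundary of the strip its norm is $\lesssim e^{M|\tau|}$, uniformly in $\nu$. We apply the Phragm\'en--Lindel\"of theorem to $D_\nu(\lambda)\cos^{-l}(\pi\lambda/4)$, with a large integer $l$, and obtain the bound in the strip.
\end{proof}

\begin{proposition}\label{p:order}
Assume Hypothesis (F). Then:
\begin{enumerate}
\item[(i)] $R_A(\lambda):L^2_\comp\to H^2_\loc$ has a finitely meromorphic extension to $\CC$. For $\lambda$ outside a discrete set, $R_A(\lambda)f$ is the only $\lambda$-outgoing solution of $(\lambda^2-A)u=f$.
\item[(ii)] There are radii $\rho_j\in[j,j+1]$, defined for large $j$, such that the circles $|\lambda-\omega|=\rho_j$ contain no resonances, and on them $\|R_A(\lambda)\|_{a,a}\lesssim\exp(\rho_j^{\,\alpha})$ for every $a>0$ and every $\alpha>2$.
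\end{enumerate}
\end{proposition}
\begin{proof}
For $\phi\in H^{1/2}(L)$ let $P(\lambda)\phi$ be the function on $\{r>0\}$ with modes $\phi_kp_{\nu_k}(r,\lambda)$. If $\eta(r)$ is a compactly supported cutoff equal to $1$ near $r=0$, then
\[
P(\lambda)=\eta P(\omega)-R_D(\lambda)(\lambda^2-A)\eta P(\omega).
\]
So Lemma~\ref{l:dirichlet} and elliptic regularity bound $P(\lambda)$ and $R_D(\lambda)$, as maps into $H^1_\loc$ and $H^2_\loc$ respectively, by a multiple of $\delta(\lambda)^{-2}e^{M|\lambda|}$.

Let $\gamma$ denote restriction to $L$ and put $N(\lambda)=\mathrm{diag}\,n_{\nu_k}(\lambda)$. Define $B(\lambda):H^1(X_0)\to H^1(X_0)^*$ by
\[
\langle B(\lambda)u,v\rangle=\int_{X_0}\big(\nabla u\cdot\nabla\bar v+(\lambda^2-\tfrac14-V)u\cdot\bar v\big)+\langle N(\lambda)\gamma u,\gamma v\rangle.
\]
Let $\lambda\notin\cZ$. Matching normal derivatives on $L$, we see that $u$ is a $\lambda$-outgoing solution if and only if $u=P(\lambda)\gamma u+R_D(\lambda)f$ for $r>0$ and
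\begin{equation}\label{weak}
\langle B(\lambda)u,v\rangle=\int_{X_0}f\cdot\bar v+\big\langle\partial_rR_D(\lambda)f|_{r=0},\gamma v\big\rangle\quad\text{for all }v\in H^1(X_0).
\end{equation}
Since $n_\nu(\omega)>0$, the operator $B(\omega)$ is coercive. Write $B(\omega)^{-1}B(\lambda)=I+K(\lambda)$, so that $K(\omega)=0$. The singular values of the embedding $H^1(X_0)\to L^2(X_0)$ and of $\gamma:H^1(X_0)\to L^2(L)$ are $O(j^{-1/2})$. We split the modes at $\nu_k=2\la$ and use Lemma~\ref{l:n}(iii). This gives $K=K_1+K_2$ with
\begin{equation}\label{singular}
s_j(K_1)\lesssim\la^2/j,\qquad\mathrm{rank}\,K_2\lesssim\la,\qquad\|K_2\|\lesssim\la\,\delta(\lambda)^{-2}.
\end{equation}
Thus $K$ is a finitely meromorphic family of Hilbert--Schmidt operators. The meromorphic Fredholm theorem \cite[Appendix C]{DZ} and \eqref{weak} prove (i).

Surround each $z\in\cZ$ by a disc of radius $(1+|z|)^{-3}$. The set $\cZ$ has $O(\rho^2)$ points of modulus at most $\rho$, so these radii have a finite sum. Outside the discs, \eqref{singular} gives
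\begin{equation}\label{detbound}
\prod_j\big(1+s_j(K(\lambda))^2\big)\le e^{M\la^2}.
\end{equation}
The polar parts of $K$ have bounded rank and order. Hence there is a canonical product $g$ of order at most two such that $g\det(I-K^2)$ is entire. By \eqref{detbound} and the maximum principle, this function has order at most two. It is nonzero at $\omega$. By \ref{A:min} we can choose the $\rho_j$ so that the circles avoid the discs above and, on the circles, $|\det(I-K^2)|\gtrsim\exp(-\rho_j^{\,\alpha})$ for every $\alpha>2$. Now $(I+K)^{-1}=(I-K)(I-K^2)^{-1}$, so \ref{A:det}, \eqref{detbound} and \eqref{weak} prove (ii).
\end{proof}

\section{A sector with finitely many resonances}\label{s4}

In this section we fix $\vartheta<\pi/2$ and let $\lambda$ be large with $|\arg\lambda|\le\vartheta$. We write $p_k$ and $\Phi_k$ for $p_{\nu_k}(\cdot,\lambda)$ and $\Phi_{\nu_k}$, and we put
\[
G=\mathrm{diag}\sqrt{\cosh\pi\nu_k}.
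\]
For $f\in L^2(X_a)$ with $a>-d$, we define the sequence $J(\lambda)f$ by
\[
(R_A(\lambda)f)_{[k]}(r)=(J(\lambda)f)_k\,p_k(r),\qquad r>a.
\]
If $a'>a$, then $|p_k|\gtrsim e^{-\Phi_k(a')}$ on $[a,a']$ by Lemma~\ref{l:wkb}. Therefore
\begin{equation}\label{extract}
|(J(\lambda)f)_k|\lesssim e^{\Phi_k(a')}\,\big\|(R_A(\lambda)f)_{[k]}\big\|_{L^2(a,a')}.
\end{equation}

Next we construct solutions that grow in the funnels. For $\phi\in G^{-1}L^2(L)$ let $\Psi\phi$ be the function on $Y$ with modes $\phi_kp_k(-r)$. By Lemma~\ref{l:wkb} and the strict inequality $\mathrm{gd}\,r<\pi/2$, the series converges in $H^2_\loc(Y)$. Choose $0<d'<d''<d$ and a smooth function $\chi(r)$ that vanishes for $r$ near $-d$ and equals $1$ for $r\ge-d''$. Extend $\chi$ by zero to $X$, and put
\[
E(\lambda)\phi=\chi\Psi\phi+R_A(\lambda)[A,\chi]\Psi\phi,\qquad\varrho(\lambda)\phi=J(\lambda)[A,\chi]\Psi\phi.
\]
Then $(\lambda^2-A)E(\lambda)\phi=0$ on $X$, and
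\begin{equation}\label{Emodes}
(E(\lambda)\phi)_{[k]}(r)=\phi_k\,p_k(-r)+(\varrho(\lambda)\phi)_k\,p_k(r),\qquad r>-d''.
\end{equation}
Two choices of $\chi$ give solutions whose difference lies in $L^2(X)$ and hence vanishes. So $E$ and the \textit{reflection operator} $\varrho$ do not depend on $\chi$. They are holomorphic in $\lambda$.

\begin{lemma}\label{l:three}
For all $a,b>-d$, $\eps>0$ and $0<d'<d$,
\begin{gather*}
\|\varrho(\lambda)\|_{L^2(L)\to L^2(L)}\lesssim e^{-2d'\sigma},\qquad
\|G^{-1}J(\lambda)\|_{L^2(X_a)\to L^2(L)}\lesssim e^{(a+\eps)\sigma},\\
\|E(\lambda)G^{-1}\|_{L^2(L)\to L^2(X_b)}\lesssim e^{b\sigma}.
\end{gather*}
\end{lemma}
\begin{proof}
We may increase $d'$ and assume $d'\ge-b$. The function $h=[A,\chi]\Psi\phi$ is supported in $X_{-d''}$. By \eqref{phase}, $\Phi_k(-d'')\le-d'\sigma-c(|\lambda|+\nu_k)$. So \eqref{wkb} gives
\[
\|h\|\lesssim\sup_k\big((|\lambda|+\nu_k)e^{\Phi_k(-d'')}\big)\|\phi\|\lesssim e^{-d'\sigma}\|\phi\|.
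\]
Now \eqref{extract} with $a=-d''$ and $a'=-d'$ gives $\|J(\lambda)h\|\lesssim e^{-d'\sigma}\|h\|$. This is the first estimate. The second follows from \eqref{extract} with $a'=a+\eps$ and the last assertion of Lemma~\ref{l:wkb}. The same assertion gives $\|\chi\Psi G^{-1}\phi\|_{L^2(X_b)}\lesssim e^{b\sigma}\|\phi\|$. Since $\|R_A(\lambda)h\|\lesssim e^{-d'\sigma}\|\phi\|$, the third estimate follows.
\end{proof}

We introduce the trace class operator
\begin{equation}\label{T}
T(\lambda)=G^{-1}\varrho(\lambda)G^{-1}.
\end{equation}

\begin{lemma}\label{l:formula}
If $I-\sin(\pi\lambda)T(\lambda)$ is invertible and $\lambda$ lies outside a discrete set, then
\begin{equation}\label{key}
R_A(-\lambda)=R_A(\lambda)+\sin(\pi\lambda)\,E(\lambda)G^{-1}\big(I-\sin(\pi\lambda)T(\lambda)\big)^{-1}G^{-1}J(\lambda).
\end{equation}
\end{lemma}
\begin{proof}
Let $f\in L^2_\comp$ and $\phi\in G^{-1}L^2(L)$. The function $u=R_A(\lambda)f+E(\lambda)\phi$ solves $(\lambda^2-A)u=f$. By \eqref{Emodes}, for large $r$ its modes are
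\[
u_{[k]}(r)=\phi_k\,p_k(-r)+(Jf+\varrho\phi)_k\,p_k(r).
\]
By \eqref{connect}, $u$ is $(-\lambda)$-outgoing if $G^2\phi=\sin(\pi\lambda)(Jf+\varrho\phi)$. This equation is solved by
\[
G\phi=\sin(\pi\lambda)\big(I-\sin(\pi\lambda)T\big)^{-1}G^{-1}Jf.
\]
It remains to apply the uniqueness statement in Proposition~\ref{p:order}(i).
\end{proof}

\begin{theorem}\label{t:sector}
Assume Hypothesis (F), and let $0<\vartheta<\vartheta_d=\arctan(2d/\pi)$. Then the sector $|\arg(-\lambda)|\le\vartheta$ contains only finitely many resonances. Moreover, for all $a,b>-d$ and $\eps>0$,
\begin{equation}\label{sectorbound}
\|R_A(-\lambda)-R_A(\lambda)\|_{a,b}\lesssim e^{\pi|\tau|+(a+b+\eps)\sigma}\quad\text{for large $\lambda$ with }|\arg\lambda|\le\vartheta.
\end{equation}
\end{theorem}
\begin{proof}
Choose $d'<d$ with $\pi\tan\vartheta<2d'$. By Lemma~\ref{l:three},
\[
\|\sin(\pi\lambda)T(\lambda)\|\lesssim e^{\pi|\tau|-2d'\sigma}\le e^{-(2d'-\pi\tan\vartheta)\sigma}.
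\]
So for large $\lambda$ the inverse in \eqref{key} exists and has norm at most $2$. Lemmas~\ref{l:three} and \ref{l:formula} give \eqref{sectorbound} outside a discrete set. Thus the meromorphic function $R_A(-\lambda)$ is locally bounded there and has no poles.
\end{proof}

\section{Complete expansions of the cosine and sine functions}\label{s5}

We first define the weights. Fix $\vartheta\in(0,\vartheta_d)$ such that the two rays $\arg(\omega-\lambda)=\pm\vartheta$ contain no resonances. This excludes only countably many values of $\vartheta$. The rays divide the half-plane $\sigma<\omega$ into three sectors,
\[
\Omega_0=\{|\arg(\omega-\lambda)|<\vartheta\},\qquad\Omega_\pm=\{\tfrac\pi2<\pm\arg(\lambda-\omega)<\pi-\vartheta\}.
\]
The sectors $\Omega_\pm$ have opening $\frac\pi2-\vartheta$, and their bisectors have the directions $\pm\varphi$, where $\varphi=\frac{3\pi}4-\frac\vartheta2$. We fix $\beta$ with
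\begin{equation}\label{beta}
2<\beta<\frac{2\pi}{\pi-2\vartheta},
\end{equation}
and define for $\eps>0$
\begin{equation}\label{weight}
w_\eps(\lambda)=1\ \text{ in }\Omega_0,\qquad w_\eps(\lambda)=\exp\Big(-\eps\big(e^{\mp i\varphi}(\lambda-\omega)\big)^\beta\Big)\ \text{ in }\overline{\Omega_\pm}.
\end{equation}
By \eqref{beta}, $|w_\eps(\lambda)|\le\exp(-c\eps|\lambda-\omega|^\beta)$ in $\overline{\Omega_\pm}$. At a simple pole $\mu$, the weight just multiplies the usual resonance term by $w_\eps(\mu)$.

\begin{theorem}\label{t:expansion}
Assume Hypothesis (F). Let $a,b>-d$ and $u_0,u_1\in L^2(X_a)$, and let $\rho_j$ be the radii of Proposition~\ref{p:order}. Then for every $t>\max\{0,\,a+b+\pi\tan\vartheta\}$,
\begin{equation}\label{expansion}
C(t)u_0+S(t)u_1=\lim_{\eps\downarrow0}\ \lim_{j\to\infty}\sum_{\mu\in\cN,\ |\mu-\omega|<\rho_j}\ \Res_{\lambda=\mu}\,w_\eps(\lambda)e^{\lambda t}R_A(\lambda)(\lambda u_0+u_1).
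\end{equation}
The limits exist in $L^2(X_b)$, locally uniformly in $t$. Since $\vartheta$ can be taken arbitrarily small, \eqref{aim1} and \eqref{aim2} hold for every $t>\max\{0,a+b\}$.
\end{theorem}
\begin{proof}
Let $u$ and $F$ be as in \eqref{laplace}, and consider the absolutely convergent integral
\[
I_\eps(t)=\frac1{2\pi i}\int_{\re\lambda=\omega}w_\eps(\lambda)e^{\lambda t}F(\lambda)\,d\lambda.
\]
We compute its limit in two ways.

First, $w_\eps(\omega+i\tau)=w(\eps^{1/\beta}\tau)$, where $w(\tau)=\exp(-c_\pm|\tau|^\beta)$ for $\pm\tau\ge0$ and $\re c_\pm>0$. Since $\beta>2$, the function $w$ is of class $C^2$, and $w,w',w''$ are integrable. So its inverse Fourier transform is integrable, with integral $w(0)=1$. By \eqref{laplace}, $e^{-\omega t}I_\eps(t)$ is the convolution of an approximate identity with the function that equals $e^{-\omega t}u(t)$ for $t>0$ and $0$ for $t<0$. That function is bounded, and continuous for $t>0$. Hence
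\begin{equation}\label{first}
I_\eps(t)\to u(t)\quad\text{as }\eps\downarrow0,\text{ locally uniformly for }t>0.
\end{equation}

Second, we deform the contour. By Theorem~\ref{t:sector}, $\Omega_0$ contains finitely many resonances. For large $\lambda\in\overline{\Omega_0}$ and any $\eps'>0$ the same theorem gives
\[
\|e^{\lambda t}F(\lambda)\|_{L^2(X_b)}\lesssim|\lambda|\,e^{-t|\sigma|}\big(1+e^{(a+b+\pi\tan\vartheta+\eps')|\sigma|}\big)(\|u_0\|+\|u_1\|).
\]
By our assumption on $t$, for small $\eps'$ this decays exponentially in $|\lambda|$. On the arcs $|\lambda-\omega|=\rho_j$ in $\Omega_\pm$ we use Proposition~\ref{p:order}(ii) with $2<\alpha<\beta$. The integrand of $I_\eps$ is then $O(\exp(M\rho_j^{\,\alpha}-c\eps\rho_j^{\,\beta}))$, so the integrals over these arcs tend to zero. The residue theorem in $\Omega_+$ and $\Omega_-$ yields
\[
I_\eps(t)=\lim_{j\to\infty}\sum_{\mu\in\cN\setminus\Omega_0,\ |\mu-\omega|<\rho_j}\ \Res_{\lambda=\mu}\,w_\eps e^{\lambda t}F+\frac1{2\pi i}\int_{\partial\Omega_0}w_\eps e^{\lambda t}F\,d\lambda,
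\]
where $\partial\Omega_0$ is positively oriented. By dominated convergence, as $\eps\downarrow0$ the last term tends to the same integral without $w_\eps$. Because of the exponential decay in $\overline{\Omega_0}$, that integral is the sum of the residues of $e^{\lambda t}F$ in $\Omega_0$. Together with \eqref{first} this proves \eqref{expansion}.
\end{proof}

Theorem~\ref{t:expansion} describes a wave in the funnels only after a delay. The next result shows that the resonance terms nevertheless determine the initial data everywhere.

\begin{theorem}\label{t:unique}
Assume Hypothesis (F), and let $u_0,u_1\in L^2_\comp(X)$. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] the function $F(\lambda)=R_A(\lambda)(\lambda u_0+u_1)$ has no poles;
\item[(ii)] for some nonempty open set $\mathcal O$, the solution of \eqref{cauchy} satisfies $\|u(t)\|_{L^2(\mathcal O)}=O(e^{-\gamma t})$ as $t\to+\infty$ for every $\gamma>0$.
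\end{enumerate}
Then $u_0=u_1=0$.
\end{theorem}
\begin{proof}
Assume (ii). By \eqref{laplace}, the restriction of $F$ to $\mathcal O$ is entire. If $F$ had a pole $\mu$, its most singular Laurent coefficient would be a nonzero solution of $(\mu^2-A)v=0$ that vanishes on $\mathcal O$. This contradicts unique continuation \cite{Ar}. So (ii) implies (i).

Assume (i), and let the data be supported in $X_a$ with $a\ge0$. By Theorem~\ref{t:expansion} there is $t_0$ such that $u(t)=0$ on $X_{a+1}$ for $t>t_0$. On $X_{a+1}$ we then have $F(\lambda)=\int_0^{t_0}e^{-\lambda t}u(t)\,dt$ for all $\lambda$, and so
\begin{equation}\label{PW}
\|F(\lambda)\|_{L^2(X_{a+1})}=O(e^{t_0|\sigma|}),\qquad\sigma\le0.
\end{equation}
Fix $k$ and put $\nu=\nu_k$. For $r>a$ we have $F_{[k]}(r,\lambda)=g(\lambda)\psi_\nu(r,\lambda)$. The function $g$ is entire, because $\psi_\nu(\cdot,\lambda)$ never vanishes identically. Consider the second solution $\widetilde\psi(r,\lambda)=\Gamma(1-\lambda)\psi_\nu(r,-\lambda)$. For $\sigma\le0$ the Pochhammer symbols satisfy $|(1-\lambda)_j|\ge j!$. So the series in \eqref{jost} shows that $|\widetilde\psi|+|\widetilde\psi'|=O(\la)$ on $[a,a+1]$ for $\sigma\le0$. Computing the Wronskian at $r=+\infty$, we find
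\[
h(\lambda):=F_{[k]}\widetilde\psi'-F_{[k]}'\widetilde\psi=\frac{2\lambda\,g(\lambda)}{\Gamma(1+\lambda)}.
\]
Take $\eta\in C_c^\infty(a,a+1)$ with integral $1$. Then $h=\int F_{[k]}(2\eta\widetilde\psi'+\eta'\widetilde\psi)\,dr$. By \eqref{PW}, the function $h(\lambda)e^{t_0\lambda}/(1-\lambda)$ is bounded in the left half-plane. It vanishes at $-1,-2,\dots$, so it is identically zero by \ref{A:blaschke}. Hence $g=0$.

Thus $F(\lambda)$ vanishes for $r>a$, and by uniqueness for the Laplace transform so does $u(t)$ for all $t\ge0$. Consequently $u(t)=0$ on all of $X$ for $t>t_0$. The identity $u(t-s)+u(t+s)=2C(s)u(t)$ now gives $u\equiv0$.
\end{proof}

A \textit{resonant wave} is a function
\begin{equation}\label{wave}
U(t)=\Res_{\lambda=\mu}\,q(\lambda)e^{\lambda t}R_A(\lambda)f,
\end{equation}
where $\mu\in\cN$, $f\in L^2_\comp$, and $q$ is a scalar function holomorphic near $\mu$. It solves $U''=AU$ and has the form $e^{\mu t}\sum_jt^jv_j$, where the $v_j$ are generalized resonant states. The resonant waves belonging to one $\mu$ span a finite dimensional space. We denote by $\mathcal U$ the linear span of all resonant waves.

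\begin{theorem}\label{t:dense}
Assume Hypothesis (F). Then $\{(U(0),U'(0)):U\in\mathcal U\}$ is dense in the Fr\'echet space $H^1_\loc(X)\times L^2_\loc(X)$.
\end{theorem}
\begin{proof}
We first prove density in $L^2_\loc\times L^2_\loc$. A continuous functional on this space has the form $(U_0,U_1)\mapsto\int(U_0\cdot f_1+U_1\cdot f_0)$ with $f_0,f_1\in L^2_\comp$. Put $A'=\Delta+\frac14+V^{\mathsf T}$. This operator also satisfies Hypothesis (F), and $R_{A'}(\lambda)$ is the transpose of $R_A(\lambda)$. If the functional annihilates the data of all the waves \eqref{wave}, then
\[
\Res_{\lambda=\mu}\,q(\lambda)\int f\cdot R_{A'}(\lambda)(\lambda f_0+f_1)=0
\]
for all $\mu$, $q$ and $f$. So $R_{A'}(\lambda)(\lambda f_0+f_1)$ has no poles, and $f_0=f_1=0$ by Theorem~\ref{t:unique}. The Hahn--Banach theorem gives the density.

Now let $u$ be the wave with data in $H^1_\loc\times L^2_\loc$, which is well defined by finite speed of propagation. Choose $U_n\in\mathcal U$ whose data converge to those of $u$ in $L^2_\loc\times L^2_\loc$. Then $U_n\to u$ in $C(\RR,L^2_\loc)$. For $\eta\in C_c^\infty(\RR)$, the convolutions $\eta*U_n$ belong to $\mathcal U$. They converge to $\eta*u$ in $L^2_\loc$ together with all time derivatives, and hence in $H^2_\loc$ by the equation. Finally, the data of $\eta*u$ tend to those of $u$ in $H^1_\loc\times L^2_\loc$ when $\eta$ runs through an approximate identity.
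\end{proof}

\section{Examples and Applications}\label{s6}

\noindent\textbf{Convex co-compact hyperbolic surfaces.} Let $X$ be a non-elementary convex co-compact hyperbolic surface, $m=1$ and $V=0$. Then $X$ is the union of its compact convex core $X_0$ and finitely many funnels attached along the geodesic boundary $L$; see \cite{B2}. The lifts of $L$ to the hyperbolic plane form a family $\mathcal G$ of disjoint geodesics. The least distance between two of them is positive and is attained. It equals $\ell_\perp$, the length of the shortest geodesic arc in $X_0$ that is orthogonal to $L$ at both ends. So Hypothesis (F) holds with $d=\ell_\perp/2$, and all results of Sections~\ref{s4} and \ref{s5} apply. In this case the sector is the largest possible.

\begin{theorem}\label{t:sharp}
Let $X$ be a non-elementary convex co-compact hyperbolic surface, $V=0$, and $\vartheta_*=\arctan(\ell_\perp/\pi)$. The sector $|\arg(-\lambda)|\le\vartheta$ contains finitely many resonances if $\vartheta<\vartheta_*$, and infinitely many if $\vartheta>\vartheta_*$.
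\end{theorem}
\begin{proof}
The first assertion is Theorem~\ref{t:sector}. For the second we may assume $\vartheta_*<\vartheta<\pi/2$. We work with large $\lambda$ in the sector $|\arg\lambda|\le\vartheta$, and put
\[
\mathcal D(\lambda)=\det\big(I-\sin(\pi\lambda)T(\lambda)\big).
\]
By Lemma~\ref{l:three} and \eqref{T}, for every $\eps>0$,
\begin{equation}\label{Tbounds}
\|T(\lambda)\|_1\lesssim e^{-(\ell_\perp-\eps)\sigma},\qquad s_j(T(\lambda))\lesssim e^{-cj},\qquad\text{and so}\quad\log|\mathcal D(\lambda)|\le M|\lambda|^2.
\end{equation}

\textit{Step 1. If $\mathcal D(\lambda_0)=0$, then $-\lambda_0$ is a resonance.} In this case $\sin\pi\lambda_0\ne0$, and some matrix entry $(j,k)$ of $(I-\sin(\pi\lambda)T(\lambda))^{-1}$ has a pole at $\lambda_0$. Put $f(\lambda)=(\lambda^2-A)\big(\chi(\cosh r)^{-1/2}p_ke_k\big)$. This function is compactly supported and holomorphic in $\lambda$, and $J(\lambda)f(\lambda)=e_k$. By \eqref{key} and \eqref{Emodes}, the coefficient of $p_j(-r)$ in the $j$th mode of $R_A(-\lambda)f(\lambda)$ on $r>0$ has a pole at $\lambda_0$. The solutions $p_j(\pm r)$ are independent, since their Wronskian is $\pm2n_{\nu_j}(\lambda)\ne0$. So $R_A(-\lambda)$ has a pole at $\lambda_0$.

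\textit{Step 2. For every $\eps>0$ and all large real $\sigma$ we have $\tr T(\sigma)^2\gtrsim e^{-2(\ell_\perp+\eps)\sigma}$.} By \eqref{Emodes}, the Cauchy data of $E(\sigma)\phi$ on $L$ are $\phi+\varrho\phi$ and $N(\sigma)(\phi-\varrho\phi)$. Green's formula on $X_0$ shows that $N(\sigma)\varrho(\sigma)$ is symmetric. Since $N(\sigma)$ is diagonal and positive, all the products $T_{jk}T_{kj}$ of matrix entries are nonnegative. We keep only the modes with $\nu_j=\nu_k=0$, on which $G=I$ and $N$ is scalar. This gives
\begin{equation}\label{trace}
\tr T(\sigma)^2\gtrsim|\langle\varrho(\sigma)1,1\rangle|^2.
\end{equation}
For $\mathfrak g\in\mathcal G$ let $r_{\mathfrak g}$ be the signed distance to $\mathfrak g$, positive on the half-plane that covers a funnel. Consider
\[
W=\sum_{\mathfrak g\in\mathcal G}(\cosh r_{\mathfrak g})^{-1/2}\,p_0(-r_{\mathfrak g},\sigma),
\]
where $p_0$ now denotes $p_\nu$ with $\nu=0$. All the terms are positive solutions of $(\sigma^2-A)v=0$, and they are $O(e^{-(\sigma+1/2)|r_{\mathfrak g}|})$ for $r_{\mathfrak g}\le0$. The geodesics have disjoint collars, so $O(e^t)$ of them come within distance $t$ of any given point. Hence the series converges and defines a solution on $X$. In the funnel covered by the half-plane of $\mathfrak g$, the term of $\mathfrak g$ is $\Psi1$, and the other terms add up to $O(e^{-(\sigma-1/2)r})$. For $\sigma>1$ this is square integrable, so $W=E(\sigma)1$. Therefore, on $\mathfrak g$, the function $\varrho(\sigma)1$ is the sum of the other terms, and it is positive. By Lemma~\ref{l:wkb} it is $\gtrsim e^{-(\ell_\perp+\eps)\sigma}$ within distance $\eps$ of an endpoint of the shortest orthogeodesic. Now \eqref{trace} proves the claim.

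\textit{Step 3.} We use indicators, see \ref{A:ind}. By \eqref{Tbounds} and Step 2, the indicator of $\tr T^2$ is at most $-2\ell_\perp\cos\theta$, with equality at $\theta=0$. So equality holds for all $|\theta|<\vartheta$. The indicator of $\tr T$ is at most $-\ell_\perp\cos\theta$, and equality holds either everywhere or nowhere. Put $H(\theta)=\pi\sin\theta-\ell_\perp\cos\theta$. This function is negative on $(0,\vartheta_*)$ and positive on $(\vartheta_*,\pi/2)$. On the rays with $0<\arg\lambda<\vartheta_*$,
\[
\log\mathcal D=-\sin(\pi\lambda)\tr T-\tfrac12\sin^2(\pi\lambda)\tr T^2+O\big(\|\sin(\pi\lambda)T\|_1^3\big).
\]
The second term has indicator $2H$, and the third has exponential rate at most $3H$. If the first term has indicator $H$, it dominates. Otherwise its indicator is negative at $\vartheta_*$, and so the second term dominates just below $\vartheta_*$. In both cases, on an interval $(\vartheta_*-\eps,\vartheta_*)$ the indicator of $\log\mathcal D$ equals $lH$, with $l=1$ or $l=2$.

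Suppose that the sector $|\arg(-\lambda)|\le\vartheta$ contains only finitely many resonances. By Step 1, $\log\mathcal D$ is then holomorphic for large $\lambda$ with $|\arg\lambda|<\vartheta$. It is bounded on the real axis, and its real part is at most $M|\lambda|^2$. Apply the Borel--Carath\'eodory inequality along a chain of boundedly many discs of radius comparable to $|\lambda|$. This gives $\log\mathcal D=O(|\lambda|^2)$ in each smaller sector, so the indicator of $\log\mathcal D$ is at most $0$ on $(0,\vartheta)$. But by \ref{A:ind} it is at least $lH>0$ on $(\vartheta_*,\vartheta)$. This is a contradiction.
\end{proof}

\begin{remark}
The zeros of the Selberg zeta function of $X$ are the points $s=\frac12+\mu$ with $\mu\in\cN$, together with the topological zeros at $s=0,-1,-2,\dots$; see \cite{PP,B2}. Thus $\arctan(\ell_\perp/\pi)$ is also the critical half-angle of a sector about the negative real axis in which this function has only finitely many non-topological zeros.
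\end{remark}

\noindent\textbf{Non-self-adjoint generators with arbitrary trapping.} Hypothesis (F) places no condition on the compact part of $X$.

\begin{example}
Let $X$ be as in Theorem~\ref{t:sharp}. Change the metric in any smooth way on a compact subset of the interior of $X_0$, for instance so as to create stable closed geodesics. Add any bounded complex matrix potential supported in this subset. Then Hypothesis (F) holds for some $d>0$. Hence the resonant waves are complete, and \eqref{aim1}, \eqref{aim2} hold in $X_0$ at all positive times. In contrast with the Euclidean examples of \cite{C}, no such potential can remove the resonances. By Theorem~\ref{t:dense} there are always infinitely many of them.
\end{example}

\appendix
\section{Results from Function Theory}\label{sA}

We use the following classical facts.

\begin{enumerate}
\renewcommand{\theenumi}{(A\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}
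\item\label{A:min} (Hadamard, \cite[\S8.71]{Ti}.) Let $f\not\equiv0$ be entire of order at most two, with nonzero zeros $z_j$. Then $\sum|z_j|^{-3}<\infty$. For each $\alpha>2$ we have $|f(\lambda)|\ge\exp(-|\lambda|^\alpha)$ for all large $\lambda$ outside the discs $|\lambda-z_j|\le|z_j|^{-3}$.

\item\label{A:det} (\cite[Chapters II, V]{GK}.) Let $K$ be a Hilbert--Schmidt operator and $\Pi=\prod_j(1+s_j(K)^2)$. Then $|\det(I-K^2)|\le\Pi$. If this determinant is nonzero, then $\|(I-K^2)^{-1}\|\le\Pi/|\det(I-K^2)|$.

\item\label{A:blaschke} (Blaschke's condition.) A bounded holomorphic function in the left half-plane that vanishes at all negative integers is identically zero.

\item\label{A:ind} (\cite[Chapter I]{Le}.) Let $f$ be holomorphic and of exponential type for large $\lambda$ in an open sector of opening less than $\pi$. Its indicator $h(\theta)=\limsup_{\rho\to\infty}\rho^{-1}\log|f(\rho e^{i\theta})|$ is either identically $-\infty$, or continuous and trigonometrically convex. Let $H$ be a real linear combination of $\cos\theta$ and $\sin\theta$. If $h\le H$ with equality at one point, then $h=H$. If $h=H$ on a subinterval, then $h\ge H$ throughout the sector.
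\end{enumerate}

\end{document}
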